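\documentclass[draftcls,onecolumn]{IEEEtran}
\usepackage{amsmath,amsthm,amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\bV}{\mathbf{V}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\lp}{\langle}
\newcommand{\rp}{\rangle}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\AGL}{AGL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\Symp}{Sp}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\rank}{rank}

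\title{Equivalence and Automorphism Groups of\\ Higher-Order Tensors and Polynomials\\ in Simply Exponential Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Deciding whether two tensors or two polynomials over a finite field differ by a change of coordinates is a basic task in coding theory and cryptography. In $n$ variables over $\F_q$, exhaustive search takes time $q^{\Theta(n^2)}$. For tensors of order three, that is, for matrix codes, Qiao and Zhang recently reduced this to $q^{O(n)}$. Tensors of higher order cannot be reduced to that case without a polynomial increase in $n$.

We obtain the simply exponential bound for every fixed order. Equivalence of tensors of order $k$ can be decided, and their automorphism groups computed, in deterministic worst-case time $q^{O(k^4n)}$. This holds over every finite field and for any prescribed group of coordinate changes. The same bound holds for polynomials of degree $k$. In particular, affine equivalence of Boolean functions of bounded degree can be decided in time polynomial in the length of their truth tables.
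\end{abstract}

\section{Introduction}\label{intro}
Several public-key schemes hide an algebraic object behind a secret change of coordinates. The object is a system of polynomials in the schemes of Patarin \cite{Patarin} and a matrix code in the signature scheme MEDS \cite{MEDS}. The same changes of coordinates define equivalence when codes or Boolean functions are classified. In both settings one wants to know how quickly equivalence can be decided. A space of dimension $n$ over $\F_q$ has $q^n$ vectors but about $q^{n^2}$ bases, so the natural goal is a running time polynomial in the number of vectors.

For tensors of order three this goal has been reached. Sun \cite{Sun} was the first to obtain a subquadratic exponent, in work on $p$-groups. Ivanyos, Mendoza, Qiao, Sun and Zhang \cite{IMQSZ} lowered it to $\tilde O(n^{3/2})$; see \cite{GIQS} for characteristic two. In 2026, Qiao and Zhang obtained time $q^{O(n)}$, together with a polynomial-time isomorphism test for finite groups. We cite their results from the account in \cite{ZWZ}, which extends them to rings. We do not use these results, and we claim no priority for order three.

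For order $k\ge4$, we know of no published worst-case bound that improves on the quadratic exponent. Grochow and Qiao \cite{GQ} reduce order $k$ to order three, but their reduction increases $n$ polynomially. Some such loss is unavoidable. There are $q^{\Omega(n^k)}$ classes of tensors of order $k$, so tensors of order three over the same field need side length $\Omega(n^{k/3})$ to distinguish them. In this paper we give a direct algorithm for order $k$ that runs in time $q^{O(k^4n)}$.

Our use of fields has a parallel in Morrison's study of code equivalence \cite{Morrison}. She compares equivalence over an extension field with the more general equivalence of the expanded codes over the ground field. She also reads off the automorphism group of a Gabidulin code from the largest field over which the span of its defining vector is a vector space. We likewise expand everything over the prime field, and we track the largest field over which the remaining symmetries are linear. The growth of this field is part of our measure of progress. Recovering the field cheaply when it is hidden is what keeps the exponent linear in $n$.

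Our ingredients have the following sources. The recursion through subgroups is that of Luks \cite{Luks82}. The plan of isolating a few very large groups and treating them through local symmetries follows Babai \cite{Babai}, and our reduction to classical groups follows Aschbacher \cite{Asch}. Fixing a few slices of a tensor, and seeking a canonical subspace when they all have low rank, comes from \cite{Sun,IMQSZ}. The use of algebras with involution for bilinear forms comes from \cite{BW,IQ}. The proof depends on the classification of finite simple groups.

In Section \ref{background}, we formulate a more general problem that is suited to recursion, and we collect our tools. In Section \ref{reduction}, we reduce this problem to products of classical groups. Section \ref{classical} treats those groups, for order two in Subsection \ref{two} and for higher orders in Subsection \ref{higher}. Finally, in Section \ref{main}, we prove the main result, Theorem \ref{mainthm}, and apply it to tensors, codes and polynomials.

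\section{Background}\label{background}
\subsection{The Transporter Problem}
Fix an integer $k\ge3$ and a prime $p$. Modules are finite. Modules, dimensions, duals and tensor products are over $\F_p$ unless another field is indicated. All implied constants are absolute. We say that $M$ \emph{occurs in} $W$ if every composition factor of $M$ is a composition factor of $W$. We write $H^V$ for the group induced by $H$ on $V$, and $H^\infty$ for the last term of the derived series of $H$.

\begin{definition}\label{instance}
An \emph{instance of size $N$} consists of
\begin{enumerate}
\item a permutation group $H$ of degree at most $N^k$;
\item nonzero $H$-modules $V_1,\dots,V_k$ with $|V_i|\le N$;
\item an affine space $\A$ with an affine action of $H$, whose module of translations $M$ has dimension at most $N^k$ and occurs in $V_1\otimes\dots\otimes V_k$;
\item two points $a,b\in\A$.
\end{enumerate}
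The actions are specified on generators of $H$. The \emph{order} of the instance is the number of $V_i$ on which $H$ acts nontrivially. Its \emph{solution} is the transporter $H(a\to b)=\{h\in H\mid ha=b\}$. A nonempty transporter is described by one of its elements and generators of the stabilizer of $a$.
\end{definition}

We freely use the standard polynomial-time algorithms for permutation groups, including the reduction of generating sets \cite{Seress}. In particular, a transporter between points of an orbit of length $N^{O(k)}$ is found in time $N^{O(k)}$. Minimal normal subgroups of permutation groups can be found in polynomial time. Composition series of modules, and radicals and Wedderburn decompositions of algebras, can be found deterministically in time polynomial in $p$ and the input size \cite{Ronyai}.

We will often construct an object from $a$ in an $H$-equivariant way. It is understood that the construction is repeated for $b$, with the same choices of indices and polynomials. If it fails for $b$, the transporter is empty.

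\subsection{Classical Groups}
In this paper a \emph{classical group} is one of $S=\SL(V)$, $\Symp(V)$, $\SU(V)$, $\Omega(V)$, acting irreducibly on its natural module $V$ over a field $F$, with
\[
d=\dim_FV\ge1000k.
\]
We use the following standard facts \cite{KL}. The group $S$ is quasisimple, $\End_S(V)=F$, and $S$ has index at most $|F|^4$ in its normalizer in $\GL_{\F_p}(V)$. For $\SL(V)$ the module is not self-dual. Each of the other groups preserves a unique sesquilinear form up to scalars. An isomorphism between the simple quotients of classical groups on $V$ and $V'$ is induced by a semi-linear map from $V$ to $V'$ or to $V'^*$. Moreover, $H^1(S,V)=H^1(S,V^*)=0$ unless $S$ is symplectic and $p=2$ \cite{JP}. In that case $S$ contains a group $\Omega(V)$.

To treat all types together, we define the \emph{space} $\bV$ of $S$. For $\SL(V)$ it is $V\oplus V^*$, with the symmetric pairing given by evaluation. Otherwise it is $V$ with its form. We call $V$, and $V^*$ when present, the \emph{summands} of $\bV$, and we denote the $F$-valued pairing by $\lp\ ,\ \rp$. A \emph{graded subspace} is a sum of $F$-subspaces of the summands. In the linear and symplectic cases every vector of a summand counts as singular. An element $g\in S$ fixes a vector exactly when that vector is orthogonal to $(g-1)\bV$.

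\begin{lemma}\label{mover}
Let $A$ be a graded subspace with $\dim_FA\le100k$, and let $u\in A^\perp$ lie in a summand $X$. Then
\[
u=\sum_{s=1}^3(g_s-1)x_s
\]
for some $x_s\in X\cap A^\perp$ and $g_s\in S$ such that $(g_s-1)\bV\subseteq A^\perp$ and $\dim_F(g_s-1)\bV\le2$.
\end{lemma}
\begin{proof}
Suppose that $u$ is singular. The space $(A+Fu)^\perp$ contains singular vectors $x\in X$ and $z$ with $\lp x,z\rp=1$, where $z$ lies in a summand. Put
\[
g(y)=y+\lp y,z\rp u-\epsilon\lp y,u\rp z,
\]
with $\epsilon=-1$ in the symplectic case and $\epsilon=1$ otherwise. This transvection or Siegel transformation lies in $S$, and $gx-x=u$. For general $u$, choose singular vectors $y_1,y_2$ in a hyperbolic plane of $(A+Fu)^\perp$ such that $u+y_1+y_2$ is singular. Apply the first case to $u+y_1+y_2$, $-y_1$ and $-y_2$.
\end{proof}

We call $(g_s,x_s)_s$ a \emph{mover} for $u$. Its \emph{span} is the graded subspace spanned by the $x_s$ and the spaces $(g_s-1)\bV$. The span contains $u$ and has $F$-dimension at most $9$.

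\begin{theorem}[\cite{LL}, Theorem 1]\label{LeeLiebeck}
Let $G\le\GL_d(F)$, and suppose that the subgroup $S$ generated by its quasisimple subnormal subgroups is quasisimple and absolutely irreducible. Then $S$ is an alternating group on its fully deleted permutation module, or $S$ is a linear, symplectic, unitary or orthogonal group of dimension $d$ over a subfield of $F$, or some six vectors have trivial pointwise stabilizer in $G$.
\end{theorem}

\subsection{Canonical Subspaces}
Given a linear space $\mathcal B$ of matrices over a finite field, the algorithm of Ivanyos, Qiao and Subrahmanyam \cite{IQS} finds a subspace $U$ maximizing $\dim U-\dim\mathcal B(U)$ in deterministic polynomial time. We need the following consequence, which is a form of the Harder--Narasimhan construction. The symbol $\Ex$ denotes an average.

\begin{lemma}\label{core}
Let $(U_\omega)_{\omega\in\Lambda}$ be a nonempty list of subspaces of $W$, and let $\theta\in\{1/2,1/20\}$. The function
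\[
\Phi(L)=\Ex_\omega\dim(U_\omega\cap L)-\theta\dim L
\]
on subspaces of $W$ has a unique smallest maximizer. It can be found in time polynomial in $|\Lambda|$, $\dim W$ and $p$.
\end{lemma}
\begin{proof}
Since $\Phi(L+L')+\Phi(L\cap L')\ge\Phi(L)+\Phi(L')$, the maximizers are closed under intersection. Put $s=20(\dim W+1)$ and $t=s|\Lambda|\theta+1$. The values of $s|\Lambda|\Phi$ are multiples of $\dim W+1$. Hence the smallest maximizer of $\Phi$ is the only maximizer of
\[
s|\Lambda|\Phi(L)-\dim L=s\sum_\omega\dim(U_\omega\cap L)-t\dim L.
\]
Let $\iota_\omega:\bigoplus_{\omega'} U_{\omega'}\to W$ be projection onto $U_\omega$ followed by inclusion. Let $\mathcal B$ be spanned by the maps $\iota_\omega\otimes f$ with $f\in\Hom(\F_p^s,\F_p^t)$. Every image $\mathcal B(U)$ has the form $L\otimes\F_p^t$. The largest subspace mapped into $L\otimes\F_p^t$ is $\bigoplus_\omega(U_\omega\cap L)\otimes\F_p^s$. Thus the algorithm of \cite{IQS} finds $L$.
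\end{proof}

We call this subspace the \emph{$\theta$-core} of the list.

\section{Reduction to Classical Groups}\label{reduction}
\subsection{A Measure of Progress}
Call an instance \emph{irreducible} if $M$ and all the $V_i$ are irreducible. Any instance is solved by a sequence of irreducible ones. Choose a maximal submodule $M_1$ of $M$, and composition factors of the $V_i$ in whose product $M/M_1$ occurs. Solve the resulting instance on $\A/M_1$. If its solution is $hK$, continue with $K(a\to h^{-1}b)$ on $a+M_1$. The dimensions of the affine spaces in these irreducible instances sum to at most $\dim M$.

We will solve an irreducible instance by passing to several cosets of a subgroup. To control their number, we introduce a potential. For a nontrivial irreducible module $V$, the field $F=\End_H(V)$ is the largest field over which $H$ acts linearly. Put $n(V)=\dim V$ and $e(V)=\dim F$. Let $\tau(V)\le5$ count those groups among $\SL$, $\Symp$, $\SU$ and the one or two groups $\Omega$, of dimension $n(V)/e(V)$ over $F$, that exist and have order less than $|H^V|$. For the trivial module put $n=e=\tau=0$. We write $n_i,e_i,\tau_i$ for the values at $V_i$.

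\begin{definition}
A \emph{link} between nontrivial modules is a relation $V_i\cong V_j$ with $i<j$, or $V_i\cong V_j^*$ with $i\le j$. Its \emph{weight} is $n_i$. The \emph{potential} of $(V_1,\dots,V_k)$ is
\[
\Psi=\sum_i\bigl((2k+25)n_i-(12-\tau_i)e_i\bigr)-(\text{total weight of the links}).
\]
\end{definition}

Note that $0\le\Psi\le k(2k+25)\log_pN$.

\begin{lemma}\label{drop}
Let $K\le H$, and let each $V_i'$ be trivial or a $K$-composition factor of $V_i$. Use primes for their parameters. Then $\Psi-\Psi'$ is at least the sum of the following nonnegative terms:
\begin{enumerate}
\item $n_i-n_i'$ for every $i$;
\item $e_i'$ for every $i$ with $(n_i',e_i')\ne(n_i,e_i)$;
\item $(\tau_i-\tau_i')e_i$ for every other $i$;
\item the weights of the new links.
\end{enumerate}
\end{lemma}
\begin{proof}
Put $\Delta_i=n_i-n_i'$ and $F=\End_H(V_i)$. Suppose $\Delta_i>0$. If $K$ is reducible over $F$, then $\Delta_i\ge e_i$. Otherwise $V_i$ is a direct sum of isomorphic irreducible $\F_pK$-modules, and $\Delta_i\ge n_i/2$. In both cases $e_i\le2\Delta_i$, so the $i$th summand of $\Psi$ drops by at least $(2k+1)\Delta_i+7e_i'$.

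If $\Delta_i=0$ and $e_i'\neq e_i$, then $e_i'\ge2e_i$, and the drop is at least $7e_i'-12e_i\ge e_i'$. If neither parameter changes, the drop is $(\tau_i-\tau_i')e_i\ge0$.

Consider an old link between positions $i$ and $j$. If it survives, it loses weight $\Delta_i$. If it does not, then $n_i'+n_j'\le n_i$, because the new modules, unless one is trivial, correspond to nonisomorphic composition factors of $V_i$. The loss is then $n_i\le\Delta_i+\Delta_j$. The total loss is therefore at most $2k\sum_i\Delta_i$.
\end{proof}

\begin{definition}\label{step}
The \emph{gain} of $K\le H$ is the least value of $\Psi-\Psi'$ over all tuples of $K$-composition factors. A \emph{step} consists of a subgroup $K$ of gain $g\ge1$ and elements $h_1,\dots,h_t\in H$ such that
\[
H(a\to b)\subseteq h_1K\cup\dots\cup h_tK\qquad\text{and}\qquad t\le p^{ckg}.
\]
Here $c$ is an absolute constant, large enough for all the constructions below.
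\end{definition}

A step reduces the instance to the $t$ instances $K(a\to h_j^{-1}b)$. Our aim is to solve every irreducible instance directly or to find a step for it.

\subsection{Irreducible Linear Groups}
\begin{lemma}\label{break}
Let $V$ be a nontrivial irreducible $H$-module with $|V|\le N$. In time $N^{O(k)}$ we can either establish that $H^\infty$ induces a classical group on $V$, or find a subgroup of index $|V|^{O(k)}$ whose composition factors $V'$ on $V$ all satisfy $n(V')\le\frac34n(V)$.
\end{lemma}
\begin{proof}
We may assume $H=H^V$. Put $F=\End_H(V)$, $q=|F|$ and $d=\dim_FV$. If $|H|\le|V|^{1000k}$, take the trivial subgroup. Otherwise $d>1000k$. Let $Z$ be the group of scalars in $H$, let $B/Z$ be a minimal normal subgroup of $H/Z$, and let $\mathcal A$ be the $F$-algebra spanned by $B$. It is semisimple by Clifford's theorem.

If $\mathcal A$ is not simple, then $H$ transitively permutes $t\ge2$ homogeneous components of $V$. Take the stabilizer of the sum of $\lfloor t/2\rfloor$ of them. Its index is at most $2^t\le|V|$.

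If $\mathcal A$ is simple with center $D\ne F$, the centralizer of $D$ in $H$ is normal, with cyclic quotient of order at most $[D:F]$. Take this subgroup if it is reducible. Otherwise start again with it in place of $H$. These restarts do not change $H^\infty$, and their total index is at most $n(V)$.

If $\mathcal A$ is a proper central simple subalgebra of $\End_F(V)$, then $\mathcal A$ or its centralizer is a matrix algebra of degree $s$ with $2\le s\le\sqrt d$. The subgroup of $H$ centralizing this matrix algebra has index at most $q^{s^2}\le|V|$. Its composition factors have dimension at most $n(V)/s$.

In the remaining case $B$ is absolutely irreducible. If $B/Z$ is abelian, it has order $d^2$, and $|H|\le qd^2|\Aut(B/Z)|\le|V|^2$. If $B/Z=T^t$ with $T$ nonabelian simple and $t\ge2$, then $V$ is a tensor product over $F$ of $t$ spaces of some dimension $s\ge2$. Here $|\Aut T|\le|T|^2\le q^{2s^2}$ and $ts^2\le2d$, so $|H|\le q^{1+4d}\,t!\le|V|^6$. Both cases contradict our assumption on $|H|$.

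Thus $S=[B,B]$ is quasisimple, and one of the first two cases of Theorem \ref{LeeLiebeck} holds. In both, $S=H^\infty$ and $|H:S|\le q^{O(1)}$. If $S$ is reducible over $\F_p$, take $S$. Otherwise $S$ is classical over $F$, or it is alternating of degree $r\le d+2$ and $F=\F_p$. In the latter case, consider the vector of $V$ represented by $\lfloor r/6\rfloor$ entries $1$, equally many entries $-1$, and zeros elsewhere. Its stabilizer in $S$ preserves the set of zeros, so its composition factors have dimension at most $r-2\lfloor r/6\rfloor\le3d/4$. We find a suitable vector by trying them all.
\end{proof}

Call an irreducible tuple $(V_1,\dots,V_k)$ \emph{classical} for $H$ if $H^\infty$ induces a classical group $S_i$ on every nontrivial $V_i$, and $H^\infty$ has the same links as $H$.

\begin{lemma}\label{tuple}
In time $N^{O(k)}$ we can either establish that an irreducible tuple is classical, or find a nontrivial $V_i$ and a subgroup of index $|V_i|^{O(k)}$ with one of these properties:
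\begin{enumerate}
\item its composition factors on $V_i$ all have $n_i'\le\frac34n_i$;
\item it is irreducible on $V_i$ and on some $V_j$, and it has a new link between them.
\end{enumerate}
For a classical tuple, $H^\infty$ induces on $\bigoplus V_i$ a direct product of classical groups, one for each class of linked positions.
\end{lemma}
\begin{proof}
Apply Lemma \ref{break} to each nontrivial module. Suppose that all the groups $S_i$ are classical and that $H^\infty$ has a new link between $V_i$ and $V_j$. Take the product of $H^\infty$ with the kernel of $H$ on $V_i\oplus V_j$. An element of $H$ that is trivial on $V_i$ centralizes $S_j$. Hence the index is at most $|F|^5$, where $F$ is the field of $S_i$.

For the last assertion, suppose that $H^\infty$ does not map onto $S_i\times S_j$. Goursat's lemma then identifies the two simple quotients. The projective representations of $H^\infty$ on $V_i$ and $V_j$ therefore agree up to a semi-linear map and duality. Since $H^\infty$ is perfect, so do the linear representations, and the positions are linked. Finally, a subgroup of a product of perfect groups that maps onto every pair of factors is the whole product, as one sees by taking iterated commutators.
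\end{proof}

\begin{definition}
An irreducible instance is \emph{prepared} if the following hold:
\begin{enumerate}
\item its order $m$ is at least two, and the nontrivial modules are $V_1,\dots,V_m$;
\item $M$ does not occur in the product of a proper subfamily of $V_1,\dots,V_m$;
\item the tuple is classical, and $H^{V_i}=S_i$ for $i\le m$;
\item $H$ acts on $\A$ through the group $\Gamma$ that it induces on $\bigoplus V_i$.
\end{enumerate}
\end{definition}

\begin{proposition}\label{prepare}
In time $N^{O(k)}$ we can solve an irreducible instance, find a step for it, or make it prepared without increasing its order or potential.
\end{proposition}
\begin{proof}
Replace modules by the trivial module for as long as $M$ still occurs in the product. If the order is then at most one, $|\A|\le N$ and we solve directly.

The subgroups in Lemma \ref{tuple} have gain at least $n_i/4$, so all their cosets form a step. If the tuple is classical but $H^{V_i}\ne S_i$, take the preimage of $S_i$. Writing $F$ for the field of $S_i$, this subgroup has index at most $|F|^4$. Its gain is at least $\dim F$, because either $e_i$ increases to $\dim F$ or $\tau_i$ decreases.

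Finally, the kernel $H_0$ of $H$ on $\bigoplus V_i$ is trivial on $M$, so it acts on $\A$ by translations. These form a submodule of $M$. If this submodule is zero, the instance is prepared. Otherwise $H_0$ is transitive on $\A$, and linear algebra gives an element taking $a$ to $b$. The stabilizer of $a$ is generated by the kernel of $H_0\to M$ and by the generators of $H$, each corrected by an element of $H_0$. That kernel is the normal closure of the commutators, the $p$th powers and the linear relations of the generators of $H_0$.
\end{proof}

\subsection{Points as Forms on Orthogonal Tuples}
For a prepared instance, $\Gamma$ is the direct product in Lemma \ref{tuple}. From now on $\bV$ denotes the orthogonal sum of the spaces of its factors. Each factor has its own field, which we denote by $F$ when the factor is understood. We identify each $X_i=V_i^*$ with a summand of $\bV$; several positions may share a summand.

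A tuple $(u_1,\dots,u_m)\in\prod X_i$ is \emph{orthogonal} if $\lp u_i,u_j\rp=0$ for all $i\ne j$. Let $\cO\subseteq\bigotimes X_i$ be the span of the corresponding rank-one tensors.

\begin{lemma}\label{embed}
The module $M$ is isomorphic to a submodule of $\cO^*$.
\end{lemma}
\begin{proof}
We need $\Hom_\Gamma(\cO,M^*)\ne0$. This may be checked after extending scalars to $\overline\F_p$, where $M^*$ is semisimple. Let $L$ be one of its irreducible summands.

Each factor $S$ of $\Gamma$ is a quotient of a possibly twisted group $G(p^f)$, where $G$ is a special linear, symplectic or spin group with natural module $W$. The extension of $X_i$ is the sum of its Galois conjugates. Each conjugate is a Frobenius twist $W^{(t)}$ or $(W^*)^{(t)}$ with $0\le t<f$. The module $L$ occurs in a product of such conjugates, one for each position. Collect the positions with the same $S$ and $t$ into a \emph{block}. The product over a block is a twist of
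\[
D=W^{\otimes r}\otimes(W^*)^{\otimes s},
\]
where $s=0$ unless $G$ is special linear.

The composition factors of $D$ are modules $L(\alpha,\beta)$ whose highest weights are given by partitions with $|\alpha|\le r$ and $|\beta|\le s$. Conversely, $L(\alpha,\beta)$ occurs in $W^{\otimes|\alpha|}\otimes(W^*)^{\otimes|\beta|}$, since a product of exterior products of basis vectors is a maximal vector of that weight. Choose one composition factor in each block so that $L$ occurs in the product of their twists.

Suppose that in some block $|\alpha|+|\beta|<r+s$, or that the weight is not $p$-restricted. By the preceding observation and Steinberg's tensor product theorem, $L$ then occurs in a product of conjugates of a proper subfamily of the $X_i$. This is impossible in a prepared instance. So all the weights are restricted, with $|\alpha|=r$ and $|\beta|=s$. By Steinberg's restriction theorem, the product of their twists is irreducible for the finite group, and hence equals $L$. Both theorems are in \cite{Steinberg}.

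Within a block, call a tuple \emph{null} if its vectors are singular, mutually orthogonal and linearly independent. By Witt's theorem the null tuples form one $G$-orbit. Let $D'$ be the span of their tensors. It contains the tensor of every orthogonal tuple, since each entry in turn can be written as a sum of singular vectors that are orthogonal to, and independent of, the other entries.

Let $W_0\le W$ and $W_1\le W^*$ be spanned by the $r$ and $s$ highest weight spaces, respectively. Then $D_0=W_0^{\otimes r}\otimes W_1^{\otimes s}$ generates $D'$. It is the top piece of $D$ in the grading associated with the parabolic subgroup stabilizing $W_0$ and $W_1$. The Levi subgroup acts on it through $\GL(W_0)\times\GL(W_1)$. An irreducible polynomial $\GL_r$-module of degree $r$ with restricted highest weight is a quotient of the $r$th tensor power of the natural module \cite[Section 6.4]{Green}. So $D_0$ has an irreducible quotient $D_0/R$ of highest weight $(\alpha,\beta)$.

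The $G$-module generated by $R$ is spanned by its translates under the opposite unipotent radical, and therefore meets $D_0$ in $R$. The corresponding quotient of $D'$ is a nonzero highest weight module. Thus $D'$ maps onto $L(\alpha,\beta)$. Every null tensor generates $D'$, so it has nonzero image.

Project $\cO$ to the chosen product of conjugates, and apply these maps in all the blocks. This gives a homomorphism to $L$. It is nonzero on any tuple of singular, mutually orthogonal vectors $u_i\in X_i$ that are independent within each summand.
\end{proof}

We find such an embedding by linear algebra, and regard each $v\in M$ as a function $v(u_1,\dots,u_m)$ on orthogonal tuples. The action on $\A$ need not have a fixed point. Nevertheless, the points of $\A$ can be represented in the same way.

\begin{lemma}\label{forms}
In time $N^{O(k)}$ we can compute, for any $a\in\A$, an $\F_p$-valued function $T_a$ on orthogonal tuples that is additive in each entry and satisfies
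\[
T_{a+v}=T_a+v\quad(v\in M),\qquad T_{\gamma a}(\gamma u)=T_a(u)\quad(\gamma\in\Gamma).
\]
In particular, $a\mapsto T_a$ is injective.
\end{lemma}
\begin{proof}
Let $u$ be an orthogonal tuple. Choose a position $i$ and a mover $\mu=(g_s,x_s)_s$ for $u_i$ whose span is orthogonal to the other entries. Put
\[
T_a^\mu(u)=\sum_s(g_s^{-1}a-a)(u_1,\dots,x_s,\dots,u_m).
\]
Let $j\ne i$. By Lemma \ref{mover}, $u_j$ has a mover $\nu=(h_t,y_t)_t$ whose span is orthogonal to the span of $\mu$ and to the other entries. Then $g_s$ and $h_t$ commute, $g_s$ fixes $y_t$, and $h_t$ fixes $x_s$. Expanding $u_j$ gives
\[
T_a^\mu(u)=\sum_{s,t}(h_t^{-1}g_s^{-1}a-h_t^{-1}a-g_s^{-1}a+a)(\dots,x_s,\dots,y_t,\dots).
\]
By symmetry this equals $T_a^\nu(u)$. One $\nu$ can be chosen to serve for any two choices of $\mu$ at position $i$. Hence the value depends on neither the mover nor the position, and we call it $T_a(u)$.

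Equivariance follows from this independence. Replacing $a$ by $a+v$ adds $\sum_sv(\dots,(g_s-1)x_s,\dots)=v(u)$. For additivity at position $i$, compute all three values with one mover at another position, chosen orthogonal to both vectors being added.
\end{proof}

\section{Equivalence under Classical Groups}\label{classical}
\subsection{Instances of Order Two}\label{two}
We first extend $T_a$ to all pairs. The argument resembles the proof of the fundamental theorem of projective geometry.

\begin{lemma}\label{glue}
If $m=2$, then $T_a$ extends to a bilinear form on $X_1\times X_2$. There is one extension if $X_1\perp X_2$, and there are $|F|$ extensions otherwise.
\end{lemma}
\begin{proof}
Only the second case needs proof. For each $u\in X_1$ choose $f(u)\in X_1$ with $T_a(u,y)=\Tr\lp f(u),y\rp$ for all $y\perp u$, where $\Tr$ is the trace to $\F_p$. The vector $f(u)$ is determined modulo $Fu$, and $f(u+v)-f(u)-f(v)\in Fu+Fv$. For independent $u,v$ we can therefore define $\gamma(u,v)\in F$ by
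\[
f(v)-f(u)-f(v-u)=\gamma(u,v)\,u+\gamma(v-u,v)\,(v-u).
\]
For independent $u,v,w$, expand $f(w)-f(u)-f(v-u)-f(w-v)$ in the basis $u,v-u,w-v$, once by way of $f(v)$ and once by way of $f(w-u)$. The coefficients of $u$ give
\[
\gamma(u,v)+\gamma(v,w)=\gamma(u,w).
\]
Fix $u_0\ne0$. For $v\ne0$ put $\varphi(v)=\gamma(u_0,w)-\gamma(v,w)$, with $w\notin Fu_0+Fv$. Comparing two choices of $w$ with a third, outside the span of all the vectors involved, shows that $\varphi$ is well defined. It satisfies $\gamma(u,v)=\varphi(v)-\varphi(u)$.

Hence $f_0(v)=f(v)-\varphi(v)v$, with $f_0(0)=0$, is additive on independent pairs. It is then additive on all pairs, as one sees by adding a vector outside their span. The form $\Tr\lp f_0(u),y\rp$ extends $T_a$. Two extensions differ by an additive map that sends every $u$ into $Fu$, and such a map is a scalar.
\end{proof}

\begin{proposition}\label{ordertwo}
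For a prepared instance of order two, we can find the solution or a step in time $N^{O(k)}$.
\end{proposition}
\begin{proof}
Let $I$ be the group of maps of $\bV$ that act $F$-linearly on each summand and preserve the pairing. Then $|I:\Gamma|\le N^{O(1)}$. So a coset in $I$ can be intersected with $\Gamma$, using the action on $I/\Gamma$, and then pulled back to $H$.

We compute cosets in $I$ by a greedy procedure. Fix an $\F_p$-basis of $\bV$. Suppose that, whenever the coset is nonempty, we can test whether given images of an initial segment of the basis extend to one of its elements. Trying every image for one basis vector at a time then produces an element, as well as transversals for the chain of pointwise stabilizers. This takes $N^{O(1)}$ tests. If the procedure fails to produce a valid element, the coset is empty.

Put $(x,y)=\Tr\lp x,y\rp$, and let $*$ denote the adjoint for this form. For an extension $\beta$ of $T_a$, define $t_\beta\in\End(\bV)$ by $(t_\beta x,y)=\beta(\pi_1x,\pi_2y)$, where $\pi_i$ is the projection onto $X_i$. Let $C$ be the centralizer of $t_\beta$, of $t_\beta^*$ and of the scalar multiplications on the individual summands. The form is symmetric or alternating on the space of each factor. Hence applying $*$ twice is conjugation by a sign on each summand, and $*$ restricts to an involution of $C$.

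If $C$ is semisimple, write $C=\prod_j\End_{D_j}(Y_j)$ and $\bV=\bigoplus_jU_j\otimes_{D_j}Y_j$. Two factors exchanged by $*$ have dual spaces $Y_j$. On a stable factor, $*$ is the adjoint for a nondegenerate symmetric, alternating or Hermitian form on $Y_j$, unique up to scalars \cite[Chapter I]{KMRT}. Call this factor \emph{bad} if $p=2$, the form is symmetric but not alternating, and $\dim_{D_j}Y_j\ge2$. Its isotropic vectors then form a nonzero hyperplane $Y_j^0$.

\emph{Case 1: for some extension $\beta$, the algebra $C$ is not semisimple or has a bad factor.} Consider $\operatorname{rad}(C)\bV$ in the first situation, and the sum of the spaces $U_j\otimes Y_j^0$ over the bad factors in the second. This is a nonzero graded subspace that contains no whole summand. Let $L(\beta)$ be its first nonzero intersection with a summand. If the radical of the pairing on $L(\beta)$ is nonzero, replace $L(\beta)$ by that radical. Now $L(\beta)$ is totally isotropic or nondegenerate.

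For each extension $\beta'$ of $T_b$ that also falls under this case, compute $I(L(\beta)\to L(\beta'))$ greedily, listing a basis of $L(\beta)$ first. By Witt's theorem, the test is that the partial map defines an injective $F$-linear isometry that respects the summands and sends the chosen vectors of $L(\beta)$ into $L(\beta')$.

The resulting cosets in $H$ cover $H(a\to b)$. The stabilizer of $L(\beta)$ preserves a proper nonzero $F$-subspace of some $V_i$, so its gain is at least $\dim F$. If there is more than one coset, then $\Gamma$ has a single factor and there are at most $|F|$ cosets. We have found a step.

\emph{Case 2: otherwise.} Fix $\beta$. It suffices to compute $I(\beta\to\beta')$ for every extension $\beta'$ of $T_b$. Let $\mathcal H$ be the linear space of maps that commute with the scalars and intertwine $t_\beta,t_\beta^*$ with $t_{\beta'},t_{\beta'}^*$. The transporter consists of the isometries in $\mathcal H$. If it contains $\gamma$, then $\mathcal H=\gamma C$.

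Let $\mathcal B$ be the centralizer of $C$. Given images of $v_1,\dots,v_i$, test whether some element of $\mathcal H$ realizes them. Its restriction to $\mathcal Bv_1+\dots+\mathcal Bv_i$ is then determined; test whether this restriction is an injective isometry. These conditions are clearly necessary.

To see that they are sufficient, compose with $\gamma^{-1}$. The $\mathcal B$-submodules of $\bV$ are the spaces $\bigoplus U_j\otimes Y_j'$ with $Y_j'\le Y_j$. Let $\varepsilon\in C$ project onto such a submodule. An element $z\in C$ is isometric on it exactly when $\varepsilon^*(z^*z-1)\varepsilon=0$, that is, when $z$ preserves the forms and dual pairings on the $Y_j'$. As no factor is bad, Witt's theorem extends such injective maps to isometries of the $Y_j$. The greedy procedure therefore applies.
\end{proof}

\begin{remark}\label{subspaces}
Transporters between subspaces $L,L'$ of equal dimension in an $H$-module $W$ are instances of order two. Choose injections $j,j':E\to W$ with images $L,L'$, and let $H\times\GL(E)$ act on $E^*\otimes W$. The transporter from $j$ to $j'$ projects onto $H(L\to L')$. We use this only when $|W|\le N^2$, so the new instance has size at most $N^2$.
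\end{remark}

\subsection{Instances of Higher Order}\label{higher}
Consider a prepared instance of order $m\ge3$. Number the positions so that $n_1$ is the least of $n_1,\dots,n_m$, and put
\[
\delta=n_1/100.
\]
Every construction in this subsection takes $N^{O(k)}$ operations and $N^{O(k)}$ calls on instances of smaller order.

For an $F$-subspace $E\le X_1$ with $\dim_FE\le2k$, let $K_E$ consist of the elements of $H$ that fix every $w\in E$ and every \emph{slice} $T_a(w,\cdot,\dots,\cdot)$ with $w\in E$. Put $P_E=K_E^\infty$. Both groups decrease as $E$ increases. A composition factor of a subgroup on $V_i$ or $X_i$ is \emph{large} if its dimension exceeds $n_i-\delta$. A large factor has multiplicity one, so there is a smallest submodule having it as a composition factor.

\begin{lemma}\label{slices}
We can compute all the groups $K_E$. We then either find a step or establish the following for every $E$: each of $V_1,\dots,V_m$ has a large $K_E$-factor, and these factors form a classical tuple for $K_E$ with the original links.
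\end{lemma}
\begin{proof}
The map from $\A$ to the slices at $w$ is affine and equivariant for the stabilizer of $w$. Every $v\in M\subseteq\cO^*$ extends to a multilinear form on $\prod X_i$. Hence the functions $v(w,\cdot,\dots,\cdot)$ form a subquotient of $V_2\otimes\dots\otimes V_m$, and matching one slice is an instance of smaller order.

Choose one of the at most $p^{2kn_1}$ images under $H$ of a basis of $E$, and match the slices one after another. This computes $K_E$ and covers $H(a\to b)$ by at most $p^{2kn_1}$ of its cosets. If the gain of $K_E$ is at least $\delta$, we have a step. Otherwise, by Lemma \ref{drop}, the large factors exist and have no new links. They retain the old links because they are unique.

Apply Lemma \ref{tuple} to $K_E$ and its large factors. Suppose that it returns a subgroup of index $|V_i|^{O(k)}$ in $K_E$. In its first case, every composition factor at position $i$ has lost at least $n_i/4$ dimensions. In its second case, any tuple of factors has the new link or has a factor that is not large at one of the positions concerned. Either way the gain in $H$ is at least $n_i/4$. Since $n_i\ge n_1$, we again have a step.
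\end{proof}

We assume the second outcome from now on. A slice may still reveal a larger field. For example, the slices of $\lp Jx_1,x_2\rp\lp Jx_3,x_4\rp$ reveal $J$, which may generate a quadratic extension of $F$. The resulting gain can be far too small to pay for the choice of $E$. The next lemma avoids that choice by combining the fields seen from all the subspaces $E$. The idea of replacing a family of nearly equal objects by one canonical object is familiar from the work of Schlichting and of Bergman and Lenstra \cite{BL}.

\begin{lemma}\label{field}
Suppose that, for some $i$ and some $E$ with $\dim_FE\le k$, the $P_E$-endomorphism field of the large factor of $V_i$ is larger than $\End_H(V_i)$. Then we can find a step.
\end{lemma}
\begin{proof}
Write $V=V_i$, $n=n_i$ and $F_0=\End_H(V)$. Choose an element of the larger field that is not in $F_0$. Let $\varphi$ be its minimal polynomial over $\F_p$, of degree $t\le n$.

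We use the following observation twice. Suppose that a group has a composition factor $\bar V$ of multiplicity one in $V$. A submodule of $V\oplus V$ having $\bar V$ exactly once determines a point on the projective line over $\End(\bar V)$. Two such submodules determine the same point if and only if their intersection has the factor $\bar V$. This follows by applying the exact functor $\Hom(Q,-)$, where $Q$ is the projective cover of $\bar V$.

Consider all pairs $(E,J)$ such that $\dim_FE\le k$ and $J$ is a root of $\varphi$ in the $P_E$-endomorphism field of the large factor of $V$. Let $V_E$ be the smallest $P_E$-submodule having this factor, and let $y\mapsto\bar y$ be its quotient map onto the factor. Put
\[
G(E,J)=\{(y,z)\in V_E\oplus V_E\mid\bar z=J\bar y\}.
\]
The dimension of this space lies between $n-\delta$ and $n+\delta$.

Take two such spaces $G=G(E,J)$ and $G'=G(E',J')$. Both are $P_{E+E'}$-submodules. The maps $J$ and $J'$ induce roots of $\varphi$ in the endomorphism field of the large $P_{E+E'}$-factor. By the observation, $\dim(G\cap G')\ge n-\delta$ if these roots agree, and $\dim(G\cap G')\le2\delta$ otherwise. In terms of the subspace distance $d_S(G,G')=\dim G+\dim G'-2\dim(G\cap G')$, we have respectively
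\[
d_S(G,G')\le4\delta\qquad\text{or}\qquad d_S(G,G')\ge2n-6\delta.
\]
The first relation is therefore an equivalence relation on the pairs. It has exactly $t$ classes, and $J\mapsto J^p$ permutes them cyclically. Since $\varphi$ has no root in $F_0$, the second inequality also holds if $G'$ is replaced by $0\oplus V$ or by the graph of a scalar in $F_0$.

Let $L_1,\dots,L_t$ be the $\frac12$-cores of the classes, in cyclic order. Every member $G$ of a class has $\Phi(G)\ge(n-3\delta)/2$, and hence so does its core $L_s$. Thus some member satisfies $2\dim(G\cap L_s)-\dim L_s\ge n-3\delta$, which gives $d_S(G,L_s)\le4\delta$. Consequently
\begin{equation}\label{far}
|\dim L_s-n|\le5\delta,\qquad d_S(L_s,L_{s'})\ge2n-14\delta\quad(s\ne s'),
\end{equation}
and no $L_s$ is $0\oplus V$ or the graph of a scalar in $F_0$.

The list $L_1,\dots,L_t$ is determined by $a$ up to rotation. By Remark \ref{subspaces}, we can cover $H(a\to b)$ by at most $t$ cosets of the group $K$ that stabilizes every $L_s$.

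It remains to bound the gain. Let $V'$ be a $K$-composition factor of $V$. If $n(V')\le0.99n$, the potential drops by at least $n/100\ge t/100$. Otherwise, by \eqref{far}, each $L_s$ has the factor $V'$ exactly once, and the $L_s$ determine distinct points of the projective line. Hence $t\le p^{e(V')}+1$. Moreover $(n(V'),e(V'))\ne(n,e_i)$, since otherwise each $L_s$ would be $0\oplus V$ or the graph of a scalar in $F_0$. So the potential drops by at least $e(V')$. In all cases the gain $g$ is positive and $t\le p^{100g}$.
\end{proof}

We now also assume that the hypothesis of Lemma \ref{field} fails, and we consider only subspaces with $\dim_FE\le k$. We show first that each $P_E$ contains most of $\Gamma$, and then that each slice depends on few coordinates.

\begin{lemma}\label{levi}
For every $E$ there is an orthogonal decomposition $\bV=\bV'\oplus\bV''$ into graded subspaces, with $E\subseteq\bV''$, such that $\bV'$ has codimension less than $\delta$ in every summand. For each factor of $\Gamma$, the image of $P_E$ contains a subgroup that acts as a classical group on the corresponding part of $\bV'$, with the restricted pairing, and is trivial on the orthogonal complement of that part.
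\end{lemma}
\begin{proof}
We work in $\Gamma$. By Lemmas \ref{tuple} and \ref{slices}, $P_E$ induces a direct product of classical groups on the large factors, one for each factor of $\Gamma$. Fix one of them, $S'$, acting on the large factor $V'$ of $V=V_i$.

By Zsigmondy's theorem and the order formulas, the order of $S'/Z(S')$ has a prime divisor $r\ne p$ modulo which $p$ has order at least $\dim V'-2e_i>\delta$. Elements of $r$-power order are thus trivial on all composition factors that are not large. Consider those elements of $r$-power order that are also trivial on the large factors belonging to the other factors of $\Gamma$. They generate a group that maps onto $S'$.

Put $S''=S'$, unless $S'$ is symplectic and $p=2$, in which case let $S''$ be a subgroup $\Omega(V')$. In the group just constructed, choose a subgroup $R$ that is minimal subject to mapping onto $S''$. Then $R$ is perfect.

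We claim that $H^1(R,V')=0$. A cocycle that vanishes on the kernel of $R\to S''$ is a coboundary, since $H^1(S'',V')=0$. Any other cocycle defines a surjection from $R$ onto $V'\rtimes S''$. The preimage of the complement $S''$ then contradicts minimality. Likewise $H^1(R,V'^*)=0$.

All other $R$-composition factors of $V$ are trivial, and a perfect group acts trivially on a module with only trivial factors. Therefore $V$ is the direct sum of $V'$ and the fixed space of $R$. The same holds for $V^*$, and $R$ is trivial on the spaces of the other factors of $\Gamma$. The fixed space of $R$ in $\bV$ and its complement $[R,\bV]$ are graded and orthogonal to each other. Since the field and the links are unchanged, the restricted pairing is, up to a scalar, the pairing of the classical group $S''$.

Let $\bV'$ be the sum of the spaces $[R,\bV]$ over the factors of $\Gamma$. Its orthogonal complement contains $E$, since $P_E$ fixes $E$ pointwise.
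\end{proof}

Let $w\in X_1$. Call a multilinear form on $\prod_{i\ge2}(X_i\cap w^\perp)$ \emph{thin} if it vanishes whenever one argument lies in a certain graded subspace of $w^\perp$ that has codimension less than $\delta$ in every summand of $\bV$.

\begin{lemma}\label{thin}
Each slice $T_a(w,\cdot,\dots,\cdot)$ has a unique thin extension $B_w$. On vectors orthogonal to both $w$ and $w'$ we have $B_{w+w'}=B_w+B_{w'}$.
\end{lemma}
\begin{proof}
Apply Lemma \ref{levi} with $E=Fw$. If an entry $x_i$ of an orthogonal tuple $(w,x_2,\dots,x_m)$ lies in $\bV'$, then $T_a$ vanishes on the tuple. Indeed, apply Lemma \ref{mover} inside $\bV'$, with $A$ spanned by the $\bV'$-components of the other entries. It expresses $x_i$ as a sum of vectors $gx-x$, where $g$ preserves the slice and fixes the other entries.

Next, the slice depends only on the $\bV''$-components of its arguments. Let $x$ and $y$ be orthogonal tuples in $w^\perp$ with the same such components. By the first paragraph, we may add to any entry a vector of $\bV'$ orthogonal to the other entries. So we may assume that all the $\bV'$-components of $x$ and $y$ are independent within each summand. Choose $z_2,\dots,z_m$ successively, with the same $\bV''$-components, so that $z_i$ is orthogonal to $z_j$ for $j<i$ and to $x_j,y_j$ for $j>i$. These conditions prescribe pairings with independent vectors in the nondegenerate space $\bV'$. They can be met while keeping all the $\bV'$-components independent. Now change $x$ into $z$ one entry at a time, and do the same for $y$. All intermediate tuples are orthogonal, and each change lies in $\bV'$. Hence the three values agree.

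In the same way, any tuple in $w^\perp$ can be made orthogonal by altering its $\bV'$-components. Define $B_w$ to be the value of the slice on the altered tuple. To check additivity at a position, first alter the other entries so that they are orthogonal and have independent $\bV'$-components. Then alter the two vectors being added. Thus $B_w$ is a thin extension.

Finally, suppose that a signed sum of at most three thin forms vanishes on the orthogonal tuples in their common domain. The intersection of their graded subspaces contains a nondegenerate graded subspace of codimension less than $6\delta$ in each summand. Any tuple can be made orthogonal by adding vectors from this subspace, and doing so changes none of the values. So the sum is zero. This proves both uniqueness and the last assertion.
\end{proof}

\begin{proposition}\label{orderhigh}
For a prepared instance of order $m\ge3$, we can find the solution or a step with $N^{O(k)}$ operations and $N^{O(k)}$ calls. Each call is on an instance of size $N$ and order less than $m$, or on one of size $N^2$ and order at most two.
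\end{proposition}
\begin{proof}
If $T_a=0$, then $a$ is fixed by $H$ and the instance is solved. So let $T_a\ne0$, and assume that Lemmas \ref{slices} and \ref{field} give no step.

For $i=2,3$, let $U_E^i\le V_i$ be the annihilator of the smallest $P_E$-submodule of $X_i$ having the large factor. Then $\dim U_E^i<\delta$. List these spaces as $E$ runs through the $F$-spans of all $k$-tuples in $X_1$, and compute the $\frac1{20}$-core $L^i$. Since $\Phi(L^i)\ge0$, we have $\dim L^i<20\delta<n_i$. If $L^i\ne0$, its stabilizer has positive gain, and Remark \ref{subspaces} covers $H(a\to b)$ by at most one coset. This is a step.

We complete the proof by showing that $L^2=L^3=0$ is impossible. Write $F$ for the field of $X_1$, and put $q=|F|$ and $e=e_1$. Choose an orthogonal tuple $(x_1,\dots,x_m)$ on which $T_a$ is nonzero. Let $X\le X_1$ consist of the vectors orthogonal to $x_4,\dots,x_m$. For $w\in X$ consider the bilinear form
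\[
A_w=B_w(\cdot,\cdot,x_4,\dots,x_m).
\]
Below, all random vectors are independent and uniform in $X$ unless stated otherwise. Put $r=\Ex\rank A_w$. On the subspace of $X$ orthogonal to $x_2$ and $x_3$, the map $w\mapsto A_w(x_2,x_3)$ is linear and nonzero. Hence
\begin{equation}\label{positive}
r\ge\tfrac12q^{-2}.
\end{equation}

Let $W_w^i\le V_i$ be the annihilator of the kernel of $A_w$ at position $i$, and let $D_w^i$ be the annihilator of $X_i\cap w^\perp$. Then
\[
D_w^i\subseteq W_w^i\qquad\text{and}\qquad\dim(W_w^i/D_w^i)=\rank A_w.
\]
If $X_i\perp X_1$, then $D_w^i=0$. Otherwise the pairing identifies $V_i$ with $X_1$ and $D_w^i$ with $Fw$. Since $|X|\ge p^{n_1-ke}$ and $n_1\ge1000ke$, every fixed subspace $\Sigma\le V_i$ of dimension at most $20\delta$ satisfies
\begin{equation}\label{rare}
\Pr[D_w^i\cap\Sigma\ne0]\le q|\Sigma|/|X|\le p^{-n_1/2}.
\end{equation}

If $w\in E$, then $B_w$ is $P_E$-invariant by uniqueness. Its kernel at position $i$ is a submodule of codimension less than $\delta$ in $X_i$, and so has the large factor. Therefore $W_w^i\subseteq U_E^i$.

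Now take $k$ independent uniform vectors of $X_1$, with span $E$. Their images in $X_1/X$ are dependent over $F$. Choose a nontrivial dependence as a function of these images. The corresponding combination of the vectors lies in $E$ and is uniform in $X$. Thus $L^i=0$ implies
\begin{equation}\label{spread}
\Ex\dim(W_w^i\cap L)\le\tfrac1{20}\dim L\qquad\text{for every }L\le V_i.
\end{equation}

Put $o_i=\Ex\dim(W_w^i\cap W_{w'}^i)$. We first bound $o_2+o_3$ from below. Restrict $A_w$ and $A_{w'}$ to vectors orthogonal to both $w$ and $w'$. Regard the restrictions as linear maps $A,A'$ from a subspace of $X_2$ to the dual of a subspace of $X_3$. By Lemma \ref{thin}, $A+A'$ is the restriction of $A_{w+w'}$. We have
\[
\rank A=\operatorname{codim}(\ker A+\ker A')+\dim A(\ker A').
\]
The first term is the dimension of the intersection of the row spaces of $A$ and $A'$. These row spaces lie in the images of $W_w^2$ and $W_{w'}^2$ modulo $D=D_w^2+D_{w'}^2$. The modular law gives
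\[
(W_w^2+D)\cap(W_{w'}^2+D)=(W_w^2\cap W_{w'}^2)+D.
\]
For the second term, $A(\ker A')$ lies in the images of both $A$ and $A+A'$. The same argument applies to these images, since $D_w^3+D_{w'}^3=D_w^3+D_{w+w'}^3$. Hence
\[
\rank A\le\dim(W_w^2\cap W_{w'}^2)+\dim(W_w^3\cap W_{w+w'}^3).
\]
Moreover $\rank A=\rank A_w$ whenever $D_{w'}^i\cap W_w^i=0$ for $i=2,3$. For each $w$, this has probability at least $1/2$ by \eqref{rare}. Since $w$ and $w+w'$ are independent, averaging gives
\begin{equation}\label{lower}
o_2+o_3\ge r/2.
\end{equation}

For an upper bound, fix $i$, take random $w_0,\dots,w_{20}$, and put
\[
Q_j=W_{w_0}^i\cap(W_{w_1}^i+\dots+W_{w_j}^i),\qquad \ell=\Ex\dim Q_{20}.
\]
The space $Q_j$ contains both $Q_{j-1}$ and $W_{w_0}^i\cap W_{w_j}^i$. By \eqref{spread},
\[
\Ex\dim Q_j\ge\Ex\dim Q_{j-1}+o_i-\ell/20.
\]
Summing over $j$ gives $o_i\le\ell/10$. Outside an event covered by \eqref{rare}, $Q_{20}$ meets $D_{w_0}^i$ trivially, and so has dimension at most $\rank A_{w_0}$. Its dimension is always at most $\rank A_{w_0}+e$. With \eqref{positive} we obtain $\ell\le r+ep^{-n_1/2}\le2r$. Thus $o_2+o_3\le2r/5$, which contradicts \eqref{lower}.
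\end{proof}

\section{Equivalence for Tensors, Codes and Polynomials}\label{main}
We can now assemble the algorithm.

\begin{theorem}\label{mainthm}
Every instance of size $N$ in the sense of Definition \ref{instance} can be solved deterministically in time $N^{O(k^4)}$.
\end{theorem}
\begin{proof}
Split the instance into irreducible ones. Treat each by Propositions \ref{prepare}, \ref{ordertwo} and \ref{orderhigh}. When a step is found, solve its instances in the same way and take the union of the resulting cosets. This union is the transporter, so it is again empty or a coset.

For the moment, regard the calls in Proposition \ref{orderhigh} as subroutines. We claim that an irreducible instance of potential $\Psi$ gives rise to at most $p^{(ck+1)\Psi}\dim M$ irreducible instances, including itself. After a step of gain $g$, each of the at most $p^{ckg}$ new instances splits into irreducible ones whose dimensions sum to at most $\dim M$. Their potentials are at most $\Psi-g$ by Lemma \ref{drop}. By induction, the total is at most
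\[
1+p^{ckg}\,p^{(ck+1)(\Psi-g)}\dim M\le p^{(ck+1)\Psi}\dim M.
\]
Since $\Psi=O(k^2\log_pN)$, the recursion visits $N^{O(k^3)}$ irreducible instances.

The order never increases. Instances of order at most two make no subroutine calls, and so take time $N^{O(k^3)}$. The same bound therefore holds for the calls of size $N^2$. By Proposition \ref{orderhigh}, each further increase of the order by one multiplies the time by $N^{O(k^3)}$. The result follows.
\end{proof}

In the two corollaries, $q$ is an arbitrary prime power.

\begin{corollary}\label{tensors}
Let $T,T'\in\F_q^{n_1}\otimes_{\F_q}\dots\otimes_{\F_q}\F_q^{n_k}$, where all $n_i\le n$. Let $H\le\prod_i\GL_{n_i}(\F_q)$ be given by generators. Then $H(T\to T')$ can be computed deterministically in time $q^{O(k^4n)}$. In particular, within this time one can decide whether $T$ and $T'$ are equivalent, and find generators of the automorphism group of $T$.
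\end{corollary}
\begin{proof}
Take $N=q^n$, let $V_i$ be $\F_q^{n_i}$ expanded over $\F_p$, and let $H$ permute the disjoint union of the $V_i$. The tensor product over $\F_q$ is a quotient of the tensor product over $\F_p$, so Theorem \ref{mainthm} applies.
\end{proof}

\begin{remark}
The same proof covers semi-linear equivalence. Permutations of the factors, which generalize matrix transposition, require at most $k!$ calls. A linear code of dimension $r$ in a space of $k$-tensors is described by a tensor of order $k+1$ whose last index runs through a basis of the code. Equivalence and automorphism groups of such codes can thus be computed in time $q^{O(k^4(n+r))}$.
\end{remark}

\begin{corollary}\label{polys}
Let $f,g$ be $r$-tuples of polynomials of degree at most $k$ in $n$ variables over $\F_q$. Let $H\le\AGL_n(\F_q)\times\AGL_r(\F_q)$ be given by generators. The set of $(A,B)\in H$ with $g=B\circ f\circ A^{-1}$ can be computed deterministically in time $q^{O(k^4(n+r))}$. Equality may be taken as polynomials or as functions, and in either case it may be taken modulo affine maps.
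\end{corollary}
\begin{proof}
Let $V$ be the space of polynomials of degree at most one, so that $|V|=q^{n+1}$. The group $H$ acts affinely on the space of $r$-tuples. Multiplication of polynomials exhibits the module of translations as a quotient of $V^{\otimes k}\otimes\F_q^r$. Passing to functions, or working modulo affine maps, gives a further quotient. Apply Theorem \ref{mainthm} with $k+1$ in place of $k$.
\end{proof}

\section{Discussion}
For every fixed order or degree, equivalence of tensors and of polynomials over a finite field can be decided in time polynomial in the number of vectors of the underlying spaces. No assumption is needed on the characteristic, on nondegeneracy, or on the group of allowed maps. Luks \cite{Luks99} showed that equivalence of Boolean functions under permutations and negations of the variables can be decided in time $2^{O(n)}$. Corollary \ref{polys} gives this bound for the full affine group whenever the degree is bounded. It also gives it for extended-affine equivalence of maps $\F_2^n\to\F_2^n$ of bounded degree.

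The constants in our exponents are large, and the algorithm is not a practical attack on any scheme. Two questions lie beyond the present method. The first is whether arbitrary Boolean functions can be tested for affine equivalence in time $2^{O(n)}$. Our bound improves on exhaustive search only for degree $o(n^{1/4})$. The second is whether the dependence on the dimension $r$ of a code can be removed from the exponent. This would cover matrix codes of constant rate, such as the expanded Gabidulin codes studied in \cite{Morrison}.

\end{document}
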